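\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\marked}{\mathbb{M}}
\newcommand{\surf}{(\Sigma,\marked)}
\newcommand{\bS}{\overline{\Sigma}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\StabD}{\operatorname{Stab}_\triangle}
\newcommand{\AutD}{\operatorname{Aut}_\triangle}
\newcommand{\SphD}{\operatorname{Sph}_\triangle}
\newcommand{\Quad}{\operatorname{Quad}_\heartsuit}
\newcommand{\MCG}{\operatorname{MCG}}
\newcommand{\Br}{\operatorname{Br}}
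\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\orb}{\operatorname{orb}}

\title[Stability conditions and surfaces of positive genus]{The topology of spaces of stability conditions associated to triangulations of surfaces of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the distinguished component of the space of stability conditions on the 3-Calabi-Yau category defined by the quiver with potential of a triangulated surface. For every surface of positive genus other than a torus with one marked point, we show that its universal cover has infinite-dimensional rational homology. Thus the contractibility conjecture fails in every positive genus, closed surfaces included. For the torus with one boundary component and one marked point, we show that the component is not simply connected. For closed surfaces of genus at least two with at least two punctures, we prove that the spherical twist group is not of type $FP_\infty$. Along the way we extend the Bridgeland-Smith correspondence, at the level of universal covers, to once-punctured closed surfaces.
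\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A triangulation $\tau$ of a surface with marked points $\surf$ determines a quiver with potential \cite{Labardini}. The dg modules with finite-dimensional cohomology over its complete Ginzburg algebra form a 3-Calabi-Yau category $\D=\D\surf$. For closed surfaces of positive genus with at least two punctures the choice of potential is immaterial: there is only one non-degenerate potential up to weak right-equivalence, by Geiss-Labardini-Schr\"oer \cite{GLFS} for three or more punctures and by Geuenich-Labardini-Miranda \cite{GLM} for two.

Much of the interest in these categories, and in the classification of their potentials, comes from their realization inside Fukaya categories \cite{Smith} and from the work of Bridgeland and Smith \cite{BS}. Let $\StabD(\D)$ be the component of the space of stability conditions that contains those with standard heart. Let $\AutD(\D)$ be the group of auto-equivalences that preserve it, modulo those that act trivially on it. With a few exceptions, among them the once-punctured closed surfaces, Bridgeland and Smith identify $\StabD(\D)/\AutD(\D)$ with an orbifold $\Quad\surf$ of quadratic differentials, and establish an exact sequence
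\begin{equation}\label{eq:sequence}
1\longrightarrow\SphD(\D)\longrightarrow\AutD(\D)\longrightarrow\MCG^{\pm}\surf\longrightarrow 1,
\end{equation}
where $\SphD(\D)$ is generated by the spherical twists at the simple objects of the standard heart.

These results determine neither the homotopy type of $\StabD(\D)$ nor the group $\SphD(\D)$. A folklore conjecture, which goes back to a question of Bridgeland \cite{Bridgeland-survey}, predicts that components of spaces of stability conditions are simply connected and even contractible. It would make $\Quad\surf$ a classifying space for $\AutD(\D)$. Our main result decides the conjecture for every surface of positive genus except the once-punctured torus. We work over $\C$, with the potentials used in \cite{BS}.

\begin{thm}\label{thm:main}
Let $\surf$ be a surface of positive genus, with or without boundary.
\begin{enumerate}
\item\label{item:general} If $\surf$ is not a torus with exactly one marked point, then the universal cover of $\StabD(\D)$ has infinite-dimensional rational homology. In particular, $\StabD(\D)$ is neither contractible nor aspherical.
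\item\label{item:bordered-torus} If $\surf$ is the torus with one boundary component and one marked point, then $\StabD(\D)$ is not simply connected.
\item\label{item:punctured-torus} If $\surf$ is the once-punctured closed torus, then $\StabD(\D)$ is aspherical.
\end{enumerate}
\end{thm}

For Dynkin quivers the spherical twist group is an Artin group of finite type \cite{QW}, and so has a finite classifying space. For closed surfaces the kernel in \eqref{eq:sequence} behaves very differently.

\begin{thm}\label{thm:sph}
Let $\surf$ be a closed surface of genus $g\geq 2$ with at least two punctures, and set $N=4g-4+2|\marked|$. Then $\SphD(\D)$ has a subgroup of finite index whose $N^{\operatorname{th}}$ rational homology is infinite-dimensional. Hence the finitely generated group $\SphD(\D)$ is not of type $FP_N$, and has no classifying space of finite type.
\end{thm}

Once-punctured closed surfaces were left open in \cite{BS}, so Theorem \ref{thm:main} requires the following extension of the Bridgeland-Smith correspondence. Among the infinitely many non-degenerate potentials $S(\tau,x,n)$ of \cite{GLM}, it concerns $S(\tau,-1,1)$.

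\begin{thm}\label{thm:once}
If $\surf$ is a once-punctured closed surface of positive genus, then the universal cover of $\StabD(\D)$ is biholomorphic to the orbifold universal cover of $\Quad\surf$.
\end{thm}

Contractibility holds in Dynkin type by Qiu-Woolf \cite{QW}. For unpunctured surfaces, Qiu \cite{Qiu-twists} identified the spherical twist group with a group of surface braids, and King-Qiu \cite{KQ} proved that $\StabD(\D)$ is simply connected. Part \eqref{item:bordered-torus} of Theorem \ref{thm:main} shows that one surface has to be left out of the latter statement; see Remark \ref{rem:sharp}.

The closest earlier work is by Chen-Huang-Qiu-Yu. In \cite{CHQY1} they prove that strata of differentials of genus one with at least four zeros or at least four poles are not aspherical, and deduce counterexamples to the contractibility conjecture. This gives the non-asphericity in part \eqref{item:general} for unpunctured surfaces of genus one. In \cite{CHQY2} they prove that principal strata of holomorphic abelian differentials in genus at least three are not aspherical, and detect infinite-dimensional homology in fundamental groups of strata. One of their methods extends to further families of differentials, so it may overlap with the non-asphericity in part \eqref{item:general}.

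We borrow from \cite{CHQY1} the idea of using Zariski's hyperplane section theorem to find more commuting loops than the dimension allows. There, the group law of an elliptic curve turns the problem into one about hyperplane arrangements. No such reduction is available in higher genus. Moreover, when there are punctures $\Quad\surf$ is not a stratum: zeros may collide with double poles, and this kills loops. We work instead over a Stein quotient of Teichm\"uller space, and choose commuting Dehn twists that survive the collisions.

Section \ref{sec:preliminaries} recalls the Bridgeland-Smith correspondence and computes the fundamental groups that we need. Section \ref{sec:once} compares a closed surface with its double covers, and proves Theorem \ref{thm:once} and part \eqref{item:punctured-torus} of Theorem \ref{thm:main}. Parts \eqref{item:general} and \eqref{item:bordered-torus} are proved in Sections \ref{sec:general} and \ref{sec:torus}, and Theorem \ref{thm:sph} in Section \ref{sec:closed}.

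\section{Preliminaries}\label{sec:preliminaries}

Throughout, $\Sigma$ is a compact connected oriented surface of genus $g\geq 1$, and $\marked$ is a non-empty finite subset that meets every boundary component. Collapsing each boundary component to a point gives a closed surface $\bS$. Let $P_2\subseteq\bS$ be the set of punctures, and let $P$ consist of the punctures and the collapsed boundary components. Set $d_p=2$ for $p\in P_2$, and $d_p=k+2$ if $p$ comes from a boundary component with $k$ marked points. We write
\[
s=|P|,\qquad N=4g-4+\sum_{p\in P}d_p,\qquad n=2g-2+N+s.
\]
The inequality
\begin{equation}\label{eq:ample}
N\geq 2g+2
\end{equation}
holds if and only if $\surf$ is not a torus with exactly one marked point.

Let $\mathcal{T}$ be the Teichm\"uller space of $(\bS,P)$, and let $E\to\mathcal{T}$ be the vector bundle whose fibre over a curve $C$ is $H^0(C,\omega_C^{2}(\sum d_pp))$. Its total space has dimension $n$. By the \emph{zeros} of $\phi\in E$ we mean its zeros as a section of this line bundle, which has degree $N$. For $p\in P_2$, let $c_p(\phi)$ be the coefficient of $z^{-2}dz^2$ in a local coordinate $z$ centered at $p$; it does not depend on the coordinate. By Riemann-Roch, the forms $c_p$ are linearly independent on each fibre.

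\begin{defi}\label{def:spaces} We shall use the following spaces.
\begin{enumerate}
\item The \emph{discriminant} is the hypersurface of those $\phi\in E$ that have a multiple zero.
\item $F\subseteq E$ is the set of those $\phi$ that have $N$ distinct zeros, none of them in $P$.
\item $\widehat{E}=\{(\phi,r)\in E\times\C^{P_2}: r_p^2=c_p(\phi)\text{ for all }p\in P_2\}$. It is a contractible complex manifold.
\item $X\subseteq\widehat{E}$ is the open set where $\phi$ has $N$ distinct zeros, none of them in $P\setminus P_2$. Its universal cover is denoted $\widetilde{X}$.
\item $\widehat{F}\subseteq X$ is the preimage of $F$. It is a finite unramified cover of $F$, and it is the complement in $X$ of the hypersurfaces $r_p=0$.
\end{enumerate}
\end{defi}

The orbifold $\Quad\surf$ is the quotient of $X$ by the sign changes of the $r_p$ and the mapping classes of $(\bS,P)$ that preserve the numbers $d_p$. Its universal cover is therefore $\widetilde{X}$.

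\begin{thm}[{\cite[Theorems 1.2 and 1.3]{BS}}]\label{thm:BS}
If $\surf$ has positive genus and is not a once-punctured closed surface, then there is an isomorphism of complex orbifolds $\Quad\surf\cong\StabD(\D)/\AutD(\D)$.
\end{thm}

Hence there is a holomorphic covering $b:\widetilde{X}\to\StabD(\D)$, equivariant with respect to a surjection $\pi_1^{\orb}(\Quad\surf)\to\AutD(\D)$. We recall three features of the construction in \cite{BS}.
\begin{itemize}
\item[(BS1)] The hat-homology of $\phi\in F$ is the anti-invariant first homology of the double cover defined by $\sqrt{\phi}$, with the poles removed. These groups form a local system on $\Quad\surf$. Its pull-back to $\StabD(\D)$ is the constant system $K_0(\D)$, and periods correspond to central charges.
\item[(BS2)] Let $\tau$ be a triangulation in which every puncture has valency at least $3$. Gluing one horizontal strip for each arc $i\in\tau$ gives a saddle-free differential $\phi\in F$. Given a point of $\widetilde{X}$ over $\phi$, one can normalize $b$ so that nearby points go to stability conditions with the standard heart of $\tau$, the central charge of the simple object $S_i$ being the period of the $i^{\operatorname{th}}$ strip.
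\item[(BS3)] The subgroup $\SphD(\D)$ is normal. The twist at $S_i$ is obtained by making the central charge of $S_i$ small and moving it once around $0$. In $X$ this loop is a meridian of the discriminant, and it exchanges two zeros by a half twist along the arc $\eta_i$ dual to $i$.
\end{itemize}

\begin{lemma}[Twists and meridians]\label{lemma:meridians}
Under the hypothesis of Theorem \ref{thm:BS}, $\SphD(\D)$ is the image of the subgroup $\mathcal{N}\subseteq\pi_1(X)$ generated by all meridians of the discriminant. If $\Sigma$ is closed, then $\mathcal{N}=\pi_1(X)$.
\end{lemma}

\begin{proof}
We have $N\geq 2g+1$, so the pairs $(\phi,x)$ such that $\phi$ vanishes doubly at $x$ form a vector bundle over the universal curve. Hence the discriminant is irreducible in $E$, and all of its meridians are conjugate in $\pi_1^{\orb}(\Quad\surf)$. The first assertion now follows from (BS3). If $\Sigma$ is closed, then $X$ is the complement of the discriminant in the simply connected manifold $\widehat{E}$.
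\end{proof}

Let $\rho\in\pi_1(F)$ be the central element given by $t\mapsto e^{2\pi it}\phi$. Its square lifts to $\widehat{F}$. Since $\mathcal{T}$ is contractible and Stein \cite{BE}, its holomorphic line bundles are trivial. So the discriminant is the zero set of a holomorphic function $\delta:E\to\C$ that is homogeneous of positive degree on the fibres. As $\delta$ has no zeros on $X$ and winds non-trivially along $\rho$,
\begin{equation}\label{eq:rho}
\rho^2\text{ has infinite order in }\pi_1(X).
\end{equation}

Fix a base point of $\widehat{F}$, and let $Z\subseteq\bS$ be its set of zeros. Let $\Br$ be the braid group of $N$ unordered points in $\bS\setminus P$. The strands of a braid add up to a $1$-cycle, which gives a surjection $h:\Br\to H_1(\bS;\Z)$. We set
\[
K=\ker h.
\]
The universal curve over $\mathcal{T}$ is topologically trivial, so following the zeros defines the \emph{monodromy} $\pi_1(F)\to\Br$. The description of such fundamental groups as kernels of Abel-Jacobi maps is due to Dolgachev-Libgober \cite{DL} and Shimada \cite{Shimada} for general linear systems, and to Qiu \cite{Qiu-AJ} for spaces of quadratic differentials. We prove the version that we need, because the exact bound \eqref{eq:ample} matters here.

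For a line bundle $L$ on a curve with marked points, let $|L|^\circ\subseteq|L|$ be the set of reduced divisors that avoid the marked points.

\begin{lemma}[Families of linear systems]\label{lemma:families}
Let $B$ be a contractible complex manifold. Let $(C_t,P_t,L_t)_{t\in B}$ be a holomorphic family of curves of genus $g$ with $s$ marked points and line bundles of degree $N\geq 2g+2$. Then the inclusion of any fibre into $Y=\bigsqcup_t|L_t|^\circ$ induces an isomorphism of fundamental groups.
\end{lemma}

\begin{proof}
Each $|L_t|$ is a projective space of dimension $r=N-g$. Stratify $\Sym^NC_t$ by the multiplicities of a divisor at the marked points and the unordered list of its other multiplicities. The stratification is locally analytically trivial along each stratum, so it is a Whitney stratification. Consider a stratum whose divisors have $j$ distinct points $x_1,\ldots,x_j$ outside $P_t$. It has dimension $j$, and the differential of the Abel-Jacobi map along it has rank $g-a$, where
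\[
a=\dim H^0(\omega_{C_t}(-x_1-\cdots-x_j)).
\]

If $j\geq N-2$, then $a=0$, so $|L_t|$ is transverse to the stratum. If $j\leq N-3$, the stratum meets $|L_t|$ in dimension at most $r-3$. Indeed, the tangent space of the intersection has dimension $j-g+a$. This is at most $r-3$ when $a=0$. When $a>0$, we have $j\leq 2g-2$, and $a\leq g-j/2$ by Clifford's theorem, so $j-g+a\leq g-1\leq r-3$.

Therefore a general plane $\Pi\subseteq|L_t|$ misses the strata with $j\leq N-3$ and is transverse to the others. Trivialize the projective bundle near $t$. Both properties of $\Pi$ persist over a small ball $U\ni t$. By Thom's first isotopy lemma \cite{GM}, the spaces $\Pi\cap Y_u$, $u\in U$, form a trivial bundle $U\times\Pi^\circ$. Zariski's theorem \cite{HL,GM} says that cutting the complement of a projective hypersurface by a plane transverse to a Whitney stratification does not change the fundamental group. Hence
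\begin{equation}\label{eq:zariski}
\pi_1(\Pi^\circ)\to\pi_1(Y_u)\text{ is an isomorphism for every }u\in U.
\end{equation}

\begin{claim}\label{claim:local}
If $V\subseteq U$ is open and contractible, and $u\in V$, then $\pi_1(Y_u)\to\pi_1(Y|_V)$ is bijective.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:local}]
A point of $\Pi^\circ$ gives a section over $V$. Since $Y|_V$ is open in $V\times\mathbb{P}^r$, any path or homotopy in a fibre can be moved into all nearby fibres.

Cut a loop in $Y|_V$ into short pieces, and join each piece to the section by a continuous family of paths in the fibres. This writes the loop as a product of loops that lie in fibres and are joined to the base point along the section. By \eqref{eq:zariski}, each of these is homotopic into $V\times\Pi^\circ$. This proves surjectivity.

Next, let $\widehat{Y}$ be the union of the universal covers of the fibres, based at the section. Moving paths into nearby fibres gives local sections of $\widehat{Y}\to Y|_V$. Two such sections differ by an element of $\pi_1(\Pi^\circ)$, which is locally constant because homotopies also move into nearby fibres. So $\widehat{Y}$ is a covering of $Y|_V$ that restricts to the universal cover of $Y_u$. This proves injectivity.
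\end{proof}

The small geodesically convex open sets $V$ for a Riemannian metric on $B$ form a basis closed under non-empty finite intersections. Their poset has the weak homotopy type of $B$, so it is contractible. By van Kampen's theorem, the fundamental groupoid of $Y$ is the homotopy colimit over this poset of the fundamental groupoids of the $Y|_V$. By Claim \ref{claim:local} all transition functors are equivalences. The colimit is thus equivalent to each of its terms, and the lemma follows.
\end{proof}

\begin{prop}[The fundamental group of $F$]\label{prop:pi1}
If \eqref{eq:ample} holds, then the monodromy $\pi_1(F)\to\Br$ has image $K$ and kernel $\langle\rho\rangle$.
\end{prop}

\begin{proof}
Let $C$ be the curve at the base point, and $L=\omega_C^2(\sum d_pp)$. Lemma \ref{lemma:families} with $B=\mathcal{T}$ gives $\pi_1(|L|^\circ)\cong\pi_1(F/\C^*)=\pi_1(F)/\langle\rho\rangle$. Now keep $C$ fixed and take for $B$ the universal cover of $\Pic^N(C)$. Then $Y$ is the covering of the configuration space of $C\setminus P$ that corresponds to $K$. So $\pi_1(|L|^\circ)\to\Br$ is an isomorphism onto $K$.
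\end{proof}

\begin{lemma}[Stein quotients]\label{lemma:stein}
Let $A$ be the group generated by the Dehn twists along a pants decomposition of $\bS\setminus P$. Then every connected covering of $X/A$ has the homotopy type of a CW complex of dimension at most $n$.
\end{lemma}

\begin{proof}
The Maskit embedding identifies $\mathcal{T}$ with a domain in $\C^{3g-3+s}$, in such a way that the twist along the $i^{\operatorname{th}}$ curve translates the $i^{\operatorname{th}}$ coordinate by $2$ and fixes the others \cite{Kra}. Since $\mathcal{T}$ is Stein, $\mathcal{T}/A$ is a locally Stein open subset of $(\C^*)^{3g-3+s}$. It is therefore Stein \cite{DG}. Being Stein passes to total spaces of vector bundles, complements of hypersurfaces, closed submanifolds and unramified coverings. So every covering of $X/A$ is a Stein manifold of dimension $n$, and the Andreotti-Frankel theorem \cite{AF} applies.
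\end{proof}

\section{Once-punctured surfaces}\label{sec:once}

In this section $\Sigma$ is closed. We allow any number of punctures, since the argument will be used again in Section \ref{sec:closed}. Let $\Sigma'\to\Sigma$ be a connected unramified double cover, with deck involution $\iota$, and let $\marked'$ be the preimage of $\marked$. Primes denote the objects attached to $(\Sigma',\marked')$. This surface has at least two punctures, so Theorem \ref{thm:BS} applies to it. Pulling back differentials gives an embedding $j:X\to X'$ onto the fixed locus of $\iota$.

Choose a triangulation $\tau$ with all valencies at least $3$, and take as base point of $X$ a saddle-free differential with triangulation $\tau$. Its pull-back is saddle-free, and its triangulation is the lift $\tau'$ of $\tau$. Lift $j$ to a map $\widetilde{\jmath}:\widetilde{X}\to\widetilde{X}'$, and normalize $b'$ as in (BS2) at the image of the base point.

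\begin{prop}[Double covers]\label{prop:double}
There are a holomorphic covering $b:\widetilde{X}\to\StabD(\D)$ and an injective map $e:\StabD(\D)\to\StabD(\D')$ such that $e\circ b=b'\circ\widetilde{\jmath}$. If $|\marked|\geq 2$, then $b$ is the covering given by Theorem \ref{thm:BS}.
\end{prop}

\begin{proof}
The involution $\iota$ acts freely on the vertices of the quiver of $\tau'$. The quotient is the quiver of $\tau$, and the potential of $\tau'$ is the sum of the lifts of the terms of the potential of $\tau$. So the skew group algebra of the Ginzburg algebra of $\tau'$ is Morita equivalent to the Ginzburg algebra of $\tau$. In other words, $\D$ is the category of $\iota$-equivariant objects of $\D'$. The forgetful functor $\pi^*:\D\to\D'$ and the induction functor $\pi_*$ satisfy $\pi^*\pi_*M\cong M\oplus\iota M$.

Let $\mathcal{Y}$ be the component of the $\iota$-fixed locus of $\StabD(\D')$ that contains the invariant stability conditions with standard heart.

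\begin{claim}\label{claim:descent}
There is a biholomorphism $f:\mathcal{Y}\to\StabD(\D)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:descent}]
An invariant stability condition $\sigma'$, with central charge $Z'$, induces a stability condition $f(\sigma')$ on the equivariant category \cite{Polishchuk,MMS}. Its central charge is $\frac12Z'\circ\pi^*$, and an object $M$ is semistable of a given phase if and only if $\pi^*M$ is. The support property is inherited, because $\pi^*$ is injective on Grothendieck groups.

Both $\pi^*$ and $\pi_*$ preserve Harder-Narasimhan filtrations, and they multiply masses by $2$ and $1$, respectively. Hence $f$ preserves Bridgeland's metric \cite{Bridgeland}; in particular it is continuous and injective. It is a local biholomorphism, since $\pi^*$ identifies the invariant central charges on $\D'$ with all central charges on $\D$. Finally, $\mathcal{Y}$ is closed in $\StabD(\D')$, which is complete \cite{Woolf}. So $f(\mathcal{Y})$ is open, closed and connected in $\Stab(\D)$. It contains stability conditions with standard heart, hence it is $\StabD(\D)$.
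\end{proof}

Let $\widetilde{\iota}$ be the lift of $\iota$ to $\widetilde{X}'$ that fixes the base point. By (BS2), the equality $b'\circ\widetilde{\iota}=\iota\circ b'$ holds near the base point, hence everywhere by analytic continuation. If a covering intertwines two involutions, the fixed set upstairs is open and closed in the preimage of the fixed set downstairs. Apply this to $\widetilde{X}'\to X'$ and to $b'$. It follows that the component $W$ of the fixed set of $\widetilde{\iota}$ through the base point covers both $j(X)$ and $\mathcal{Y}$.

Thus $\widetilde{\jmath}:\widetilde{X}\to W$ is a covering, and so is $b:=f\circ b'\circ\widetilde{\jmath}$. We take $e=f^{-1}$. Near the base point, $b$ is given by the rule in (BS2). So for $|\marked|\geq 2$ it agrees with the Bridgeland-Smith covering there, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:once}]
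A closed surface of positive genus has a connected double cover, so Proposition \ref{prop:double} applies.
\end{proof}

\begin{proof}[Proof of part \eqref{item:punctured-torus} of Theorem \ref{thm:main}]
On the once-punctured torus we have $\phi=(u\wp+v)dz^2$. Its zeros are distinct if and only if $u\neq 0$ and $-v/u$ is not one of the three finite critical values of $\wp$. So $X$ is the product of $\C^*$ with a bundle over the upper half-plane whose fibre is $\C$ minus three points. Hence $\widetilde{X}$ is contractible, and Theorem \ref{thm:once} applies.
\end{proof}

\section{Surfaces of positive genus}\label{sec:general}

By Theorems \ref{thm:BS} and \ref{thm:once}, part \eqref{item:general} of Theorem \ref{thm:main} amounts to the following statement.

\begin{thm}\label{thm:homology}
If $N\geq 2g+2$, then $H_*(\widetilde{X};\Q)$ is infinite-dimensional.
\end{thm}

We assume \eqref{eq:ample} for the rest of the section. Let $\mathfrak{M}$ be the group of mapping classes of $\bS$ that fix $P$ pointwise and $Z$ setwise. Forgetting $Z$ maps $\mathfrak{M}$ onto the pure mapping class group of $(\bS,P)$, with kernel $\Br$.

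Let $\ell$ be the horizontal line field of the base differential on $\bS\setminus(Z\cup P)$. For an oriented simple closed curve $c$, let $w(c)$ be its winding number with respect to $\ell$, counted in half turns. The homotopy classes of line fields that have the same indices as $\ell$ at $Z\cup P$ form a torsor over $H^1(\bS;\Z)$. The Dehn twist $T_c$ moves $\ell$ by $\pm w(c)$ times the Poincar\'e dual of $c$. In particular,
\begin{equation}\label{eq:fix}
T_c\text{ fixes the class of }\ell\text{ if }c\text{ is separating or }w(c)=0.
\end{equation}
The next lemma is analogous to the description by Calderon-Salter \cite{CS} of the monodromy of strata of abelian differentials.

\begin{lemma}[The image of the monodromy]\label{lemma:image}
Let $A$ be as in Lemma \ref{lemma:stein}. The monodromy $\mu:\pi_1(F/A)\to\mathfrak{M}$ has central kernel $\langle\rho\rangle$. Its image consists of all mapping classes that fix the class of $\ell$ and project into $A$.
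\end{lemma}

\begin{proof}
The kernel lies in $\pi_1(F)$, so it is $\langle\rho\rangle$ by Proposition \ref{prop:pi1}. It is central because $\rho$ is an orbit of a circle action. The image fixes the class of $\ell$, surjects onto $A$, and contains $K$. It remains to see that a braid that fixes the class of $\ell$ lies in $K$.

Braids act trivially on $H^1(\bS;\Z)$, so they act on our torsor by translations. This action is trivial on $K$, and so defines a homomorphism $H_1(\bS;\Z)\to H^1(\bS;\Z)$. Pushing a zero along a simple loop $\gamma$ gives $T_{\gamma'}T_{\gamma''}^{-1}$, where $\gamma'$ and $\gamma''$ bound an annulus around $\gamma$. The zero is simple, so $w(\gamma')-w(\gamma'')=\pm1$. Our homomorphism therefore sends each member of a basis of simple loops to its Poincar\'e dual, up to sign. Hence it is injective.
\end{proof}

We now choose a pants decomposition. Fix $z_1\in Z$ and nested discs $D\subset D'$ in $\bS$ with
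\[
D\cap(Z\cup P)=P,\qquad D'\cap(Z\cup P)=P\cup\{z_1\}.
\]
Choose $g$ disjoint one-holed tori in $\bS\setminus(D'\cup Z)$. On each of them, $\ell$ differs from a constant line field of a flat torus by a cohomology class. So on non-separating simple curves of that torus, $w$ is given by a linear form on $\Z^2$. A primitive vector in its kernel gives such a curve with $w=0$.

Take these $g$ curves, the boundaries of the $g$ tori, the curve $\partial D'$ and, if $s\geq 2$, the curve $\partial D$. Complete them to a pants decomposition $\mathcal{C}$ of $\bS\setminus(Z\cup P)$. The added curves lie in the planar complement of the tori, so they are separating. By \eqref{eq:fix}, the group
\[
A_0=\langle T_c: c\in\mathcal{C}\rangle\cong\Z^{3g-3+N+s}=\Z^{n+g-1}
\]
fixes the class of $\ell$.

Let $\Theta\subseteq\mathfrak{M}$ be generated by the elements $T_\gamma^2$, where $\gamma$ bounds a disc that meets $Z\cup P$ in exactly one zero and one puncture. The monodromy of any meridian of a hypersurface $r_p=0$ is such an element or its inverse, because along it a zero travels twice around $p$.

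\begin{lemma}[Twists that survive the collisions]\label{lemma:survive}
The group $A_0\cap\Theta$ has rank at most $g-1$.
\end{lemma}

\begin{proof}
Let $G$ be the quotient of $\pi_1(\bS\setminus P,z_1)$ by the squares of all loops around single points of $P$. Consider three homomorphisms defined on the pure mapping class group of $(\bS,Z\cup P)$:
\begin{enumerate}
\item forget $P$;
\item forget $Z$;
\item forget $Z\setminus\{z_1\}$ and act on $G$.
\end{enumerate}
The first two kill each $T_\gamma$ as above. The third sends $T_\gamma$ either to the identity or, if $\gamma$ encloses $z_1$, to conjugation by a loop around a puncture. So all three kill $\Theta$.

Let $\varphi=\prod_{c\in\mathcal{C}}T_c^{m_c}$ lie in $\Theta$. When $P$ is forgotten, the twists along the curves contained in $D'$ become trivial, and the other curves form a pants decomposition of $\bS\setminus Z$. So $m_c=0$ for every $c$ not contained in $D'$.

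Suppose that $s=1$. Then $\varphi$ is a power of $T_{\partial D'}$, so the rank is at most $1$. If the point of $P$ is a puncture, then $g\geq 2$ by \eqref{eq:ample}. If it is not, then $\Theta$ is trivial. In both cases we are done.

Suppose that $s\geq 2$. When $Z$ is forgotten, the curves contained in $D$, including $\partial D$, remain essential and pairwise non-isotopic, because $g\geq 1$. The curve $\partial D'$ becomes isotopic to $\partial D$. Hence $\varphi=(T_{\partial D}T_{\partial D'}^{-1})^m$ for some $m$. This pushes $z_1$ around $D$, so it acts on $G$ as conjugation by $\zeta^{\pm m}$, where $\zeta$ is the loop around $D$.

The product of the $s$ generators of $\Z/2*\cdots*\Z/2$ has infinite order. So $G$ is the amalgam of this free product and the free group $\pi_1(\bS\setminus D)$ along the infinite cyclic group $\langle\zeta\rangle$. In particular, $\zeta$ is a non-trivial element of a non-abelian free subgroup of $G$, and none of its non-zero powers is central. Thus $m=0$, and $A_0\cap\Theta$ is trivial.
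\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homology}]
After forgetting $Z$, the curves of $\mathcal{C}$ that remain essential are isotopic to members of a single pants decomposition of $\bS\setminus P$. Let $A$ be the corresponding group of twists. By Lemma \ref{lemma:image} and \eqref{eq:rho}, $\mu^{-1}(A_0)$ is a central extension of $\Z^{n+g-1}$ by $\Z$. It is therefore nilpotent of Hirsch length $n+g$, and so is its subgroup of finite index
\[
\Lambda_1=\mu^{-1}(A_0)\cap\pi_1(\widehat{F}/A).
\]

The kernel $R$ of $\pi_1(\widehat{F}/A)\to\pi_1(X/A)$ is generated by the meridians of the hypersurfaces $r_p=0$. So $\mu(R)\subseteq\Theta$. Moreover, $R\cap\langle\rho\rangle$ is trivial by \eqref{eq:rho}. Thus $\mu$ embeds $\Lambda_1\cap R$ in $A_0\cap\Theta$. By Lemma \ref{lemma:survive}, the image of $\Lambda_1$ in $\pi_1(X/A)$ is a finitely generated nilpotent group of Hirsch length
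\[
k\geq(n+g)-(g-1)=n+1.
\]
Let $\Lambda$ be a torsion-free subgroup of finite index in this image. It is the fundamental group of a closed orientable aspherical manifold of dimension $k$.

Suppose that $H^*(\widetilde{X};\Q)$ is finite-dimensional. Let $d$ be the top degree in which it is non-zero, and let $V$ be the $\Lambda$-module dual to $H^d(\widetilde{X};\Q)$. The corner term of the spectral sequence of $\widetilde{X}\to\widetilde{X}/\Lambda$, together with Poincar\'e duality for $\Lambda$, gives
\[
H^{k+d}(\widetilde{X}/\Lambda;V)\cong H^k(\Lambda;V^*\otimes V)\cong(V^*\otimes V)_\Lambda.
\]
The trace shows that the last space is non-zero. Since $k+d>n$, this contradicts Lemma \ref{lemma:stein}. Theorem \ref{thm:homology} is proved.
\end{proof}

\section{The torus with one marked point on the boundary}\label{sec:torus}

Let $\surf$ be the torus with one boundary component and one marked point. Here $P=\{p\}$, $d_p=N=3$ and $X=F$. The leading coefficient at $p$ gives a splitting $F\cong(F/\C^*)\times\C^*$. The factor $F/\C^*$ is the complement of the discriminant in a bundle of affine planes over $\mathcal{T}$. Hence the group $\mathcal{N}$ of Lemma \ref{lemma:meridians} is $\pi_1(F/\C^*)$.

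\begin{lemma}[A loop with trivial monodromy]\label{lemma:kernel}
The monodromy $\mathcal{N}\to\Br$ is not injective.
\end{lemma}

\begin{proof}
Write the base curve as $C=\C/\Gamma$, with $p=0$. The fibre $|3p|^\circ$ of $F/\C^*$ consists of the unordered triples of distinct non-zero points of $C$ with sum zero. This description involves only the topological group $C$, so $F/\C^*\to\mathcal{T}$ is a trivial bundle and $\mathcal{N}=\pi_1(|3p|^\circ)$.

We use the localization argument for arrangements, as in \cite{CHQY1}. In the plane $V=\{x+y+z=0\}\subseteq\C^3$, consider the six linear forms
\[
x,\quad y,\quad z,\quad x-y,\quad y-z,\quad z-x.
\]
Let $V_\Gamma$ be the set where none of them takes a value in $\Gamma$, and let $V_0\supseteq V_\Gamma$ be the set where none of them vanishes. Then $V_\Gamma$ is a covering of $|3p|^\circ$. For a small ball $U$ around $0$, the composition $U\cap V_0\subseteq V_\Gamma\subseteq V_0$ is a homotopy equivalence. So $\pi_1(V_0)$ embeds in $\mathcal{N}$. This group is the product of $\Z$ and a free group of rank $5$.

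On $\pi_1(V_0)$, the monodromy factors through the fundamental group of the complement of the six planes in $\C^3$, which is the pure braid group $PB_4$. The lines in which these planes intersect are spanned by non-zero vectors with entries $0$ and $1$, and none of these vectors lies in $V$. So $\mathbb{P}(V)$ is transverse to the projectivized arrangement, and $\pi_1(V_0)\to PB_4$ is surjective by Zariski's theorem for lines. It is not injective, because $PB_4$ contains $\Z^3$ and $\pi_1(V_0)$ does not.
\end{proof}

\begin{proof}[Proof of part \eqref{item:bordered-torus} of Theorem \ref{thm:main}]
Fix a triangulation $\tau$, and let $BT\subseteq\Br$ be generated by the half twists along the dual arcs $\eta_i$. For unpunctured surfaces, Qiu \cite{Qiu-twists} proved that the group generated by these half twists is isomorphic to the spherical twist group, by an isomorphism that matches the standard generators.

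We need his theorem only for the torus with two marked points on its boundary, obtained by gluing a triangle to the boundary of $\Sigma$. The quiver with potential of $\tau$ is a restriction of that of the enlarged triangulation. So $\D$ is the triangulated subcategory of the larger category generated by the $S_i$ with $i\in\tau$, and the twists at these objects preserve it. Every relation among our half twists still holds on the larger surface. Restricting to $\D$, we get a surjection $BT\to\SphD(\D)$.

Suppose that $\StabD(\D)$ is simply connected. Then $\AutD(\D)=\pi_1^{\orb}(\Quad\surf)$, and $\SphD(\D)=\mathcal{N}$ by Lemma \ref{lemma:meridians}. By (BS3), the monodromy maps this group onto $BT$. We obtain surjections
\[
BT\longrightarrow\mathcal{N}\longrightarrow BT.
\]
The group $BT$ is finitely generated, and it is residually finite, being a subgroup of a mapping class group \cite{Grossman}. So every surjective endomorphism of $BT$ is injective, and both arrows are isomorphisms. This contradicts Lemma \ref{lemma:kernel}.
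\end{proof}

\begin{remark}\label{rem:sharp}
Here $N=2g+1$, so Lemma \ref{lemma:kernel} shows that the bound in Proposition \ref{prop:pi1} cannot be lowered to $2g+1$. Every other unpunctured surface of positive genus satisfies \eqref{eq:ample}. For those surfaces the phenomenon does not occur, in agreement with \cite{KQ}.
\end{remark}

\section{Closed surfaces of genus at least two}\label{sec:closed}

Let $\Sigma$ be closed, with $g\geq 2$ and $|\marked|\geq 2$. Then $N\geq 8$ and \eqref{eq:ample} holds. By Lemma \ref{lemma:meridians} there is a surjection $\pi_1(X)\to\SphD(\D)$. We do not know its kernel, but we can show that its elements move the zeros along null-homotopic loops.

\begin{lemma}[Auto-equivalences remember the paths of the zeros]\label{lemma:paths}
Let $\gamma\in\pi_1(X)$ have trivial image in $\SphD(\D)$. Then, along $\gamma$, each zero describes a closed loop that is null-homotopic in $\Sigma$.
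\end{lemma}

\begin{proof}
Represent $\gamma$ by a loop in $\widehat{F}$, and let $\varphi$ be its monodromy. An arc $\beta$ that joins two zeros, and otherwise avoids $Z\cup P$, lifts to a closed curve on the double cover defined by $\sqrt{\phi}$. This gives a hat-homology class $\widehat{\beta}$, defined up to sign. Interior crossings of two arcs lift in pairs, so
\[
\widehat{\beta}\cdot\widehat{\beta'}\equiv|\partial\beta\cap\partial\beta'|\pmod 2.
\]
By (BS1), $\gamma$ acts trivially on hat-homology, so $\widehat{\varphi\beta}=\pm\widehat{\beta}$. Hence the symmetric difference of $\partial\beta$ and $\varphi(\partial\beta)$ meets every pair of zeros in an even number of points. It is then empty or equal to $Z$, and the latter is impossible because $N>4$. So $\varphi$ preserves every pair of zeros, and therefore fixes every zero.

By Proposition \ref{prop:double}, the pull-back of $\gamma$ to a connected double cover of $\Sigma$ again has trivial image in the spherical twist group. By induction, the same holds for every tower of double covers, and so for every Galois cover whose degree is a power of $2$. By the first paragraph, the loop described by a zero lifts to a closed loop in each of these covers. Since $\pi_1(\Sigma)$ is residually free \cite{Baumslag}, it is residually a finite $2$-group. So the loop is null-homotopic.
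\end{proof}

Set $H=H_1(\Sigma;\Z)$, and let $S$ be the kernel of the map $\pi_1(\Sigma^N)\to H$ that adds the homology classes of the $N$ components. Groups of this kind were shown not to be of type $FP_N$ by Dimca-Papadima-Suciu \cite{DPS}, and we adapt their argument with local systems. Let $PK\subseteq K$ be the subgroup of pure braids. Recording the $N$ strands gives a homomorphism $\psi:PK\to S$.

\begin{lemma}[Infinitely many cycles]\label{lemma:cycles}
The image of $\psi_*:H_N(PK;\Q)\to H_N(S;\Q)$ is infinite-dimensional.
\end{lemma}

\begin{proof}
Let $\Delta\subseteq\Sigma^N$ be the set where two coordinates agree or one coordinate lies in $P$. The spaces $\Sigma^N$ and $\Sigma^N\setminus\Delta$ are aspherical, and their fundamental groups surject onto $H$. So $\psi_*$ is the map of $\Q[H]$-modules
\[
H_N(\Sigma^N\setminus\Delta;\Q[H])\longrightarrow H_N(\Sigma^N;\Q[H]).
\]
Let $\mathcal{L}$ be the fraction field of $\Q[H]$, viewed as a local system of rank one. It is flat over $\Q[H]$, so it suffices to show that the same map with coefficients in $\mathcal{L}$ is non-zero.

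Stratify $\Sigma^N$ according to which coordinates agree with each other or with which points of $P$. The closure of a stratum of complex dimension $j$ is a copy of $\Sigma^j$. On it, $\mathcal{L}$ is an exterior product of non-trivial local systems of rank one. By K\"unneth's formula, its homology and cohomology are concentrated in degree $j$, where they have dimension $(2g-2)^j$. In particular, $H_N(\Sigma^N;\mathcal{L})\neq 0$.

We claim that a closed union of strata of dimension at most $j$ has no $\mathcal{L}$-cohomology in degrees greater than $j$. This is clear for $j=0$. For a stratum $O$ of dimension $j$, the exact sequence
\[
H^{i-1}(\overline{O}\setminus O;\mathcal{L})\longrightarrow H^i_c(O;\mathcal{L})\longrightarrow H^i(\overline{O};\mathcal{L})
\]
and induction on $j$ give $H_c^i(O;\mathcal{L})=0$ for $i>j$. The claim follows by adding one stratum at a time.

Since $\Delta$ has dimension $N-1$, Lefschetz duality gives
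\[
H_N(\Sigma^N,\Sigma^N\setminus\Delta;\mathcal{L})\cong H^N(\Delta;\mathcal{L})=0.
\]
So $H_N(\Sigma^N\setminus\Delta;\mathcal{L})$ surjects onto the non-zero space $H_N(\Sigma^N;\mathcal{L})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sph}]
By Lemma \ref{lemma:paths}, the permutation of the zeros defines an action of $\SphD(\D)$ on $Z$. Let $\operatorname{Sph}^0$ be its kernel, which has finite index. By the same lemma, the loops described by the zeros define a homomorphism $\operatorname{Sph}^0\to\pi_1(\Sigma^N)$. Its image lies in $S$ by Proposition \ref{prop:pi1}.

Let $K'\subseteq\pi_1(\widehat{F})$ consist of the loops that fix every zero and along which $\delta$ has winding number $0$. Then $K'$ meets $\langle\rho\rangle$ trivially, and $K'\langle\rho\rangle$ has finite index in $\pi_1(F)$. By Proposition \ref{prop:pi1}, the monodromy identifies $K'$ with a subgroup of finite index of $PK$. The restriction of $\psi$ to this subgroup factors as
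\[
K'\longrightarrow\operatorname{Sph}^0\longrightarrow S.
\]
By transfer, $H_N(K';\Q)\to H_N(PK;\Q)$ is surjective. Lemma \ref{lemma:cycles} now shows that $H_N(\operatorname{Sph}^0;\Q)$ is infinite-dimensional. Since type $FP_N$ passes to subgroups of finite index, $\SphD(\D)$ is not of type $FP_N$.
\end{proof}

\begin{remark}
Our arguments leave three questions open:
\begin{enumerate}
\item whether $\StabD(\D)$ is simply connected for closed surfaces;
\item whether it is contractible for all surfaces of genus zero;
\item what it is for the potentials $S(\tau,x,n)$ of \cite{GLM} with $n\geq 2$.
\end{enumerate}
\end{remark}

\end{document}
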